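\documentclass[a4paper,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\title[Homology of symplectic derivation Lie algebras in a fixed genus]
{Asymptotic structure of the homology of symplectic derivation Lie algebras in a fixed genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary~17B40, Secondary~17B56, 17B65, 57K20}
\keywords{derivation Lie algebra, free Lie algebra, abelianization, symplectic representation, Johnson homomorphism}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\fh}{\mathfrak{h}}
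\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\Coker}{Coker}

\begin{document}

\begin{abstract}
Let $\fh_{g,1}$ be the Lie algebra of symplectic derivations of the free Lie algebra on the first rational homology group of a surface of genus $g$. For every fixed $g\geq 1$, we determine the homology of its positive part asymptotically as the degree tends to infinity.

First we prove that the proportion of $\fh_{g,1}(k)$ which survives in the abelianization tends to a positive limit. The limit is an explicit infinite product, and it is the same in every $\Sp$-isotypical component. In particular, the abelianization of the full Lie algebra $\fh_{g,1}$ is infinite dimensional and has the largest possible growth rate $2g$. Second we show that the higher homology is negligible, except for the part of $H_2$ which comes from the center. Third we obtain the corresponding results for closed surfaces and for the $\Sp$-invariant Lie subalgebra.

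Finally we show that the Johnson cokernel of a closed surface of genus at least $3$ is asymptotically a free module over the Johnson image.
\end{abstract}

\maketitle

\section{Introduction and statements of the main results}\label{sec:intro}

Fix an integer $g\geq 1$. We write $H$ for the first rational homology group of a compact oriented surface of genus $g$ with connected boundary, $\cL_{g,1}$ for the free graded Lie algebra on $H$, and $\omega_0\in\cL_{g,1}(2)$ for the symplectic class. The derivations of $\cL_{g,1}$ which kill $\omega_0$ form a graded Lie algebra $\fh_{g,1}=\bigoplus_{k\geq 0}\fh_{g,1}(k)$. Its degree $0$ part is the Lie algebra of $\Sp=\Sp(2g,\Q)$, and its positive part $\fh^+_{g,1}$ is the target of the Johnson homomorphisms \cite{morita93}. For $g\geq 2$, a closed surface gives two more Lie algebras. One is the Lie algebra $\fh^+_{g,*}$ of derivations of positive degree of $\cL_g=\cL_{g,1}/(\omega_0)$. The other is its quotient $\fh_g^+$ by the inner derivations. The homology groups of all these Lie algebras are graded, and a subscript $k$ indicates the part of degree $k$.

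Which elements of $\fh_{g,1}$ are sums of brackets? In their study of the invariant Lie subalgebra $\fh_{g,1}^{\Sp}$, Morita, Sakasai and Suzuki \cite{mss15} single out this problem. They also ask when two such expressions of one element differ by a non-trivial class in $H_2$, and which of the other $\Sp$-components remain in $H_1(\fh^+_{g,1})$.

Morita's traces \cite{morita93} give abelian quotients $S^{2k+1}H$ of $\fh^+_{g,1}$, and it was once conjectured that nothing else survives in degrees greater than $1$ (see \cite{morita06}). Conant, Kassabov and Vogtmann \cite{ckv} found further quotients related to modular forms, and Conant \cite{conant} found still more. In a fixed genus, each of these families grows polynomially with the degree. Less is known about the invariant part
$$
H_1(\fh_{g,1})_k=H_1(\fh^+_{g,1})_k^{\Sp}\qquad (k\geq 1).
$$
For $k=2n$ and large $g$, Kontsevich \cite{kontsevich} identified it with $H^{2n-1}(\mathrm{Out}\,F_{n+1};\Q)$. Computer calculations show that this group is non-trivial for $k=12$ (Bartholdi \cite{bartholdi}) and for $k=14,16$ (Grego, V\'itek and Willwacher \cite{gvw}). Morita, Sakasai and Suzuki \cite{mss18} proved that $H_1(\fh_{g,1})_{12}\neq 0$ for every $g\geq 2$, and Massuyeau and Sakasai \cite{ms} applied this to the group of homology cylinders. As far as we know, it has not been decided for any $g\geq 2$ whether $H_1(\fh_{g,1})$ is finite dimensional.

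We give an asymptotic answer to these questions in every genus. Let $[X:\lambda]$ denote the multiplicity, in an $\Sp$-module $X$, of the irreducible representation with Young diagram $\lambda$.

\begin{definition}
A sequence of $\Sp$-modules $X_k$ has {\it density $\delta$ in} $\fh_{g,1}$ if
$$
\lim_{k\to\infty}\frac{\dim X_k}{\dim\fh_{g,1}(k)}=\delta
\qquad\text{and}\qquad
\lim_{\substack{k\to\infty\\ k\equiv|\lambda|\ \mathrm{mod}\ 2}}\frac{[X_k:\lambda]}{[\fh_{g,1}(k):\lambda]}=\delta
$$
for every $\lambda$ with at most $g$ rows. Density in $\fh_g^+$ is defined in the same way.
\end{definition}

The parity condition is needed because $-1\in\Sp$ acts on $\fh_{g,1}(k)$ by $(-1)^k$.

\begin{thm}\label{thm:main}
For any $g\geq 1$, the infinite product
$$
\delta_{g,1}=\Bigl(1-\frac1{4g^2}\Bigr)^{-1}\ \prod_{j=1}^\infty\Bigl(1-\frac1{(2g)^{j}}\Bigr)^{\dim\fh_{g,1}(j)}
$$
converges to a number between $0$ and $1$, both excluded, and the following hold.

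$\mathrm{(i)}$ The abelianization $H_1(\fh^+_{g,1})_k$ has density $\delta_{g,1}$ in $\fh_{g,1}$.

$\mathrm{(ii)}$ The group $H_2(\fh^+_{g,1})_k$ has density $\delta_{g,1}/4g^2$.

$\mathrm{(iii)}$ The sum $\bigoplus_{q\geq 3}H_q(\fh^+_{g,1})_k$ has density $0$.
\end{thm}

The classes in $\mathrm{(ii)}$ have a simple origin. Up to density $0$, they are the products of elements of $H_1$ with the central element $\ad\omega_0$.

\begin{cor}\label{cor:main}
For any $g\geq 1$, there is a constant $c_g>0$ such that
$$
\dim H_1(\fh_{g,1})_k\ \sim\ \delta_{g,1}\dim\fh_{g,1}(k)^{\Sp}\ \sim\ c_g\,\frac{(2g)^k}{k^{\,g^2+g/2+2}}
$$
as $k\to\infty$ through even integers. In particular, $H_1(\fh_{g,1})$ is infinite dimensional. Moreover, every irreducible representation $\lambda$ of $\Sp$ occurs in $H_1(\fh^+_{g,1})_k$ for all sufficiently large $k\equiv|\lambda|\ \mathrm{mod}\ 2$.
\end{cor}

\begin{example}
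We have $\delta_{1,1}\approx 0.469$, $\delta_{2,1}\approx 0.00217$ and $\log\delta_{g,1}=-2g^2+O(g)$ (see Section \ref{sec:const}). Thus in genus $1$ about $47\%$ of the symplectic derivations of large degree are indecomposable.
\end{example}

For closed surfaces the number $2g$ is replaced by the growth rate of $\cL_g$.

\begin{thm}\label{thm:closed}
For $g\geq 2$, set $\rho=g-\sqrt{g^2-1}$. Then
$$
\delta_g=\prod_{j=1}^\infty(1-\rho^j)^{\dim\fh_g^+(j)}>0,
$$
and the homology groups of $\fh^+_g$ and $\fh^+_{g,*}$ have the densities in $\fh_g^+$ which are listed in Table $\ref{tab:closed}$.
\end{thm}

\begin{table}[h]
\caption{Densities of the homology groups for closed surfaces}
\begin{center}
\begin{tabular}{|c|c|c|c|c|}
\hline
 & $H_1$ & $H_2$ & $H_3$ & $\bigoplus_{q\geq 4}H_q$\\
\hline
$\fh_g^+$ & $\delta_g$ & $0$ & $0$ & $0$\\
\hline
$\fh_{g,*}^+$ & $\delta_g$ & $2g\rho\,\delta_g$ & $\rho^2\delta_g$ & $0$\\
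\hline
\end{tabular}
\end{center}
\label{tab:closed}
\end{table}

Next we regard $\fh_{g,1}^{\Sp}$ as a Lie algebra in its own right.

\begin{thm}\label{thm:inv}
For $g\geq 1$, set
$$
\delta^{\Sp}_{g,1}=\prod_{j>2}\bigl(1-(2g)^{-j}\bigr)^{\dim\fh_{g,1}(j)^{\Sp}}>0 .
$$
As $k\to\infty$ through even integers, the dimensions of
$$
H_1(\fh^{\Sp}_{g,1})_k,\qquad H_2(\fh^{\Sp}_{g,1})_k,\qquad \bigoplus_{q\geq3}H_q(\fh^{\Sp}_{g,1})_k,
$$
divided by $\dim\fh_{g,1}(k)^{\Sp}$, tend to $\delta^{\Sp}_{g,1}$, $\delta^{\Sp}_{g,1}/4g^2$ and $0$ respectively.
\end{thm}

Our last result concerns the rational Johnson image $\Img\tau_g\subset\fh_g^+$ and the cokernel $\Coker\tau_g=\fh_g^+/\Img\tau_g$. The stable structure of the Johnson image is known by the work of Kupers and Randal-Williams \cite{krw} and of Naef and Willwacher \cite{nw}. We consider the opposite range, where the degree is large compared with the genus.

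\begin{thm}\label{thm:johnson}
Let $g\geq 3$ and let $\rho$ be as in Theorem $\ref{thm:closed}$.

$\mathrm{(i)}$ The ratio $\dim\Img\tau_g(k)/\dim\fh_g^+(k)$ tends to $0$ exponentially.

$\mathrm{(ii)}$ The space of generators $H_0(\Img\tau_g;\Coker\tau_g)_k$ has density
$$
\prod_{j=1}^\infty(1-\rho^j)^{\dim\Img\tau_g(j)}>0
$$
in $\fh_g^+$, while $\bigoplus_{q\geq1}H_q(\Img\tau_g;\Coker\tau_g)_k$ has density $0$.
\end{thm}

\begin{remark}
The results are asymptotic. They give no explicit cocycles and no bound for the first degree in which a representation appears. They also do not tell us which classes survive when the genus is increased.
\end{remark}

The proofs go as follows. In Section \ref{sec:growth} we observe that the Hilbert series of $\fh_{g,1}$ converges {\it at} its radius of convergence, because $\dim\fh_{g,1}(k)\sim(2g)^{k+2}/k^2$. As a consequence, most chains of large degree consist of one large factor and several small ones, and the problem is to understand how small derivations act on large ones. This step is an algebraic form of the ``one big jump'' principle of probability theory \cite{cnw}.

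The main point is that, modulo the center, this action is asymptotically free. In Section \ref{sec:tensor} we prove such a statement for an abelian Lie algebra acting on tensor powers, by means of Kostant's theorem \cite{kostant}. In Section \ref{sec:upper} we degenerate the adjoint action to an action of this kind, and we obtain an upper bound for the abelianization. In Section \ref{sec:free} we show that a smaller abelianization could not generate the Lie algebra. The bound is therefore attained, and this forces the higher homology to be negligible. Section \ref{sec:johnson} treats the Johnson cokernel, and in Section \ref{sec:const} we evaluate $\delta_{g,1}$.

Two classical results suggested this approach. One is Anick's observation \cite{anick} that the Hilbert series of a finitely generated graded algebra diverges at its radius of convergence. The other is the theorem of Bryant and Kov\'acs \cite{bk} that high Lie powers of a module over a finite group contain free submodules, provided that no non-trivial element acts as a scalar.

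\section{Growth of $\fh_{g,1}$ and $\fh_g^+$}\label{sec:growth}

In this section, we fix our notation and estimate the multiplicities in the two Lie algebras.

All graded vector spaces are finite dimensional in each degree. For such a space $X$, we write $h_X(t)=\sum_k\dim X(k)\,t^k$. If $X$ is a graded $\Sp$-module, we write $\ch X=\sum_k[X(k)]\,t^k$, with coefficients in the representation ring. The symbols $X^{\geq\ell}$, $X^{<\ell}$ and so on denote the sums of the components in the indicated degrees.

We treat the bordered case (B) and the closed case (C) simultaneously:
\begin{align*}
&\mathrm{(B)}\quad g\geq 1, && P=\cL_{g,1}, && p(t)=1-[H]t, && \rho=1/2g,\\
&\mathrm{(C)}\quad g\geq 2, && P=\cL_{g}, && p(t)=1-[H]t+t^2, && \rho=g-\sqrt{g^2-1}.
\end{align*}
In both cases $\rho<1$ is the smallest root of the polynomial obtained from $p$ by putting $[H]=2g$. The center of $P$ is trivial (see \cite{ak} for (C)). The trivial module over the enveloping algebra $UP$ has the free resolution
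\begin{equation}\label{eq:res}
0\to UP\otimes\Q\omega_0\to UP\otimes H\to UP\to\Q\to0,
\end{equation}
where the first term is omitted in case (B) (see Labute \cite{labute} for (C)). In terms of a symplectic basis, the first map sends $u\otimes\omega_0$ to $\sum_i(ux_i\otimes y_i-uy_i\otimes x_i)$. In particular $\ch UP=1/p$.

Let $\fa$ be the image of $\fh^+_{g,1}$ in $\Der P/\ad P$. In case (B), the centralizer of $\omega_0$ in $P$ is $\Q\omega_0$. Hence $\fa=\fh^+_{g,1}/\Q\zeta$, where $\zeta=\ad\omega_0$ is a central element of degree $2$. In case (C), the map $\fh^+_{g,1}\to\fh^+_{g,*}$ is surjective \cite[Section 3]{mss15}, so that $\fa=\fh_g^+$. For $k\geq1$, the module $\fh_{g,1}(k)$, respectively $\fh^+_{g,*}(k)$, is the kernel of the surjective bracket map $H\otimes P(k+1)\to P(k+2)$. It follows that in both cases
\begin{equation}\label{eq:cha}
t^2\ch\fa\equiv-p\,\ch P\qquad\text{modulo polynomials in $t$}.
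\end{equation}

To handle dimensions and multiplicities together, let $G$ be either the trivial group or $\Sp$. For finite dimensional $\Sp$-modules $V$ and $X$, set
$$
m_V(X)=\dim(V\otimes X)^G,\qquad b=2+\tfrac12\dim G,\qquad \gamma_k=\rho^{-k}k^{-b}.
$$
Then $m_V$ is additive in exact sequences, and $m_V(Y\otimes X)=m_{V\otimes Y}(X)$. If $G=\Sp$ and $V$ is irreducible, then $m_V(X)$ is the multiplicity of $V$ in $X$.

In all our graded $\Sp$-modules, $-1\in\Sp$ acts on the degree $k$ part by $(-1)^k$. {\it Whenever we let $k\to\infty$, we assume that $-1$ acts on $V\neq0$ by a scalar, and $k$ runs through the integers for which this scalar is $(-1)^k$.}

\begin{lem}\label{lem:growth}
There are constants $c,C>0$, independent of $V$, such that
$$
m_V(\fa(k))\leq C\dim V\,\gamma_k\quad(k\geq1),\qquad
m_V(\fa(k))\sim c\dim V\,\gamma_k\quad(k\to\infty).
$$
\end{lem}

\begin{proof}
Let $u$ be an element of the compact symplectic group $K\subset\Sp(2g,\C)$, and put $s=\tr u\in[-2g,2g]$. Let $\phi_k(u)$ be the sum of the $k$-th powers of the inverse roots of $1-st$ in case (B), or of $1-st+t^2$ in case (C). These inverse roots have modulus at most $1/\rho$. The Poincar\'e--Birkhoff--Witt theorem and M\"obius inversion give
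\begin{equation}\label{eq:witt}
\tr(u\,|\,P(k))=\frac1k\sum_{d|k}\mu(d)\,\phi_{k/d}(u^d)=\frac{\phi_k(u)}{k}+O(\rho^{-k/2})
\end{equation}
uniformly in $u$. We insert this in \eqref{eq:cha} and use the linear recursion for $\phi_k$. Up to $O(\rho^{-k/2})$, the trace of $u$ on $\fa(k)$ is then
$$
\frac{\phi_{k+2}}{(k+1)(k+2)}\ \text{ in case (B)},\qquad
\frac{\phi_{k+2}}{(k+1)(k+2)}-\frac{\phi_k}{k(k+1)}\ \text{ in case (C)}.
$$
Let $\alpha=\alpha(u)$ be an inverse root of largest modulus. In case (C) the other one has modulus at most $1$. Therefore
$$
\tr(u\,|\,\fa(k))=\frac{\alpha^k}{k^2}\bigl(\beta+O(1/k)\bigr)+O(\rho^{-k/2}),
$$
where $\beta=\alpha^2$ in case (B) and $\beta=\alpha^2-1$ in case (C). Taking $u=1$ proves the lemma for the trivial group.

For $G=\Sp$, we multiply by the character of $V$, which is bounded by $\dim V$, and integrate over $K$. The function $|\alpha|$ attains its maximum $1/\rho$ exactly at $u=\pm1$. These two maxima are non-degenerate. Indeed,
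$$
\tr(\exp\xi)=2g+\tfrac12\tr\xi^2+O(|\xi|^4),
$$
the form $\tr\xi^2$ is negative definite, and near $s=\pm2g$ the function $|\alpha|$ is smooth in $|s|$ with positive derivative. Laplace's method gives $\int_K|\alpha|^k=O(\rho^{-k}k^{-\dim K/2})$, which is the first assertion. It also gives the second one, because $\beta(\pm1)>0$ and the contributions of $1$ and $-1$ are equal under our parity convention.
\end{proof}

In particular $\dim\fa(k)=O(\rho^{-k}k^{-2})$, so that
\begin{equation}\label{eq:conv}
h_{\fa}(\rho)<\infty .
\end{equation}
Hence, for any graded subspace $W\subset\fa$, the number
$$
\delta(W)=\prod_{j\geq1}(1-\rho^j)^{\dim W(j)}
$$
is positive, and the Hilbert series of the exterior algebra $\wedge W$ converges at $\rho$. If $\fn\subset\fa$ is a graded Lie subalgebra, then
\begin{equation}\label{eq:pbw}
h_{U\fn}(\rho)=1/\delta(\fn).
\end{equation}
The constant $\delta(\fa)$ is $\delta_{g,1}$ in case (B) and $\delta_g$ in case (C).

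\section{Abelian Lie algebras acting on tensor powers}\label{sec:tensor}

In this section, we prove that certain commuting operators act almost freely on a tensor algebra $T(R)=\bigoplus_mR^{\otimes m}$. The group $\Sp$ plays no role here.

Let $R=R_0\oplus R_1$ be a sum of two positively graded vector spaces. Assume that $h_R(t)$ converges for $0<t<1$ and that $h_R(\rho)=1$. Then $h_{T(R)}$ has radius of convergence $\rho$. We regard $\Hom(R_0,R_1)$ as an abelian Lie algebra of endomorphisms of $R$, acting on $T(R)$ by derivations.

\begin{prop}\label{prop:tensor}
Let $Y\subset\Hom(R_0,R_1)$ be a non-zero finite dimensional graded space of maps of positive degree. Assume that there is a homogeneous element $e\in R_0$ such that the map $Y\to R_1$, $D\mapsto De$, is injective. Then there is a number $\sigma>\rho$ such that
$$
\sum_{q\geq1}\dim H_q(Y;T(R))_k=O(\sigma^{-k}).
$$
\end{prop}

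\begin{proof}
First we reduce to the case of matrix units. Choose a homogeneous basis $D_1,\ldots,D_r$ of $Y$ with non-decreasing degrees. Put $e_0=e$ and $e_i=D_ie$, and let $E$ be the span of $e_0,\ldots,e_r$. Write $R=E\oplus R'$, where $R'$ is the sum of graded complements to $E\cap R_0$ in $R_0$ and to $E\cap R_1$ in $R_1$. Let $E_i$ be the endomorphism of $R$ which sends $e_0$ to $e_i$ and kills $e_1,\ldots,e_r$ and $R'$. Let $\fm$ be the span of $E_1,\ldots,E_r$.

Define an auxiliary grading, called the level, by giving level $1$ to $e_0$, level $-1$ to $e_1,\ldots,e_r$, and level $0$ to $R'$. Then $E_i$ lowers the level by $2$. The difference $D_i-E_i$ kills $e_0$ and $R_1$, so that it lowers the level by at most $1$. Give level $-2$ to the generators of $\wedge Y$. The differential of the Koszul complex $\wedge Y\otimes T(R)$ is then the sum of the Koszul differential for $\fm$, which preserves the level, and terms which raise it. The complex is finite dimensional in each degree, and hence
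$$
\dim H_q(Y;T(R))_k\leq\dim H_q(\fm;T(R))_k .
$$

Next we estimate $H_q(\fm;E^{\otimes n})$. The Lie algebra $\fm$ is the nilradical opposite to the standard parabolic subalgebra of $\mathfrak{gl}(E)$ with Levi factor $\mathfrak{gl}_1\oplus\mathfrak{gl}_r$. Let $S_\kappa$ be the irreducible $\mathfrak{gl}(E)$-module with highest weight $\kappa=(\kappa_0\geq\cdots\geq\kappa_r)$. Kostant's theorem \cite{kostant} says that, for $1\leq q\leq r$, the group $H_q(\fm;S_\kappa)$ is the irreducible $(\mathfrak{gl}_1\oplus\mathfrak{gl}_r)$-module with highest weight
$$
\nu=(\kappa_q-q;\ \kappa_0+1,\ldots,\kappa_{q-1}+1,\ \kappa_{q+1},\ldots,\kappa_r).
$$
Thus every irreducible constituent of $\bigoplus_{q\geq1}H_q(\fm;E^{\otimes n})$ has a highest weight $\nu=(\nu_0;\nu_1,\ldots,\nu_r)$ with
\begin{equation}\label{eq:nu}
\nu_1>\nu_0 .
\end{equation}
Since $0\leq\nu_i\leq n+1$ for $i\geq1$, such a constituent has dimension at most $(n+2)^{r^2}$. Its multiplicity is at most the dimension $d_\nu$ of the $\nu$-weight space of $\wedge\fm\otimes E^{\otimes n}$.

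Let $0<t<1$ and put $z_i=t^{\deg e_i}$, so that $z_0>z_1\geq\cdots\geq z_r$. The Hilbert series of a subquotient of $\wedge\fm\otimes E^{\otimes n}$ is its character evaluated at $z=(z_0,\ldots,z_r)$. For an irreducible constituent with highest weight $\nu$, this value is at most its dimension times $z^\nu$, because $z_1\geq\cdots\geq z_r$. Now set
$$
z'=(\sqrt{z_0z_1},\sqrt{z_0z_1},z_2,\ldots,z_r),\qquad
\varepsilon(t)=(\sqrt{z_0}-\sqrt{z_1})^2>0 .
$$
The inequality \eqref{eq:nu} implies $z^\nu\leq (z')^{\nu}$. Hence the Hilbert series of the sum $\bigoplus_{q\geq1}H_q(\fm;E^{\otimes n})$ is at most
\begin{align*}
(n+2)^{r^2}\sum_\nu d_\nu (z')^{\nu}
&=(n+2)^{r^2}\prod_{i=1}^r\Bigl(1+\frac{z'_i}{z'_0}\Bigr)\Bigl(\sum_{i=0}^rz_i'\Bigr)^n\\
&\leq2^r(n+2)^{r^2}\bigl(h_E(t)-\varepsilon(t)\bigr)^n .
\end{align*}

Finally, the $\fm$-module $R^{\otimes m}$ is the sum, over $0\leq n\leq m$, of $\binom mn$ copies of $E^{\otimes n}\otimes (R')^{\otimes(m-n)}$, and $\fm$ acts trivially on $R'$. By the binomial theorem, the Hilbert series of $\bigoplus_{q\geq1}H_q(\fm;T(R))$ is at most
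$$
2^r\sum_{m\geq0}(m+2)^{r^2}\bigl(h_R(t)-\varepsilon(t)\bigr)^m .
$$
We have $h_R(\rho)-\varepsilon(\rho)<1$. By continuity, the last series converges at some $t=\sigma>\rho$, and the claim follows.
\end{proof}

\section{An upper bound for the abelianization}\label{sec:upper}

The purpose of this section is to prove the following estimate. The constant $c$ is that of Lemma \ref{lem:growth}.

\begin{prop}\label{prop:upper}
For any finite dimensional graded $\Sp$-submodule $W\subset\fa$, we have
$$
\limsup_{k\to\infty}\ \frac{m_V\bigl((\fa/[W,\fa])(k)\bigr)}{\gamma_k}\ \leq\ \delta(W)\,c\dim V .
$$
\end{prop}

We first recall the description of symplectic derivations by trees. For a Lie algebra $\mathfrak g$, let $F(\mathfrak g)$ be the quotient of $S^2\mathfrak g$ by the relations $[x,y]\cdot z=x\cdot[y,z]$. Derivations of $\mathfrak g$ act on $F(\mathfrak g)$, and inner derivations act trivially. If $\mathfrak g=\Lie(R)$ is free, then $F(\mathfrak g)$ is the space of Lie spiders, that is, of unitrivalent trees with leaves labelled by $R$ modulo the antisymmetry and IHX relations. We use two standard facts (see \cite{kontsevich}, \cite{levine}, \cite{cv}). The first is the exact sequence
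\begin{equation}\label{eq:tree}
0\to F(\Lie(R))\xrightarrow{\ \eta\ }R\otimes\Lie(R)\xrightarrow{[\ ,\ ]}\Lie(R)\to R\to0,
\end{equation}
which is natural in $R$. Here $\eta$ sends a tree to the sum, over its leaves, of the label of the leaf tensored with the Lie monomial obtained by taking this leaf as the root. The second is that, for $R=H$, the resulting isomorphisms $\eta:F(\cL_{g,1})(k+2)\cong\fh_{g,1}(k)$ satisfy $\eta(Df)=[D,\eta(f)]$ for all $D\in\fh_{g,1}$.

For the proof of the proposition we need three lemmas.

\begin{lem}\label{lem:tree}
The map $\eta$ induces surjections $F(P)(k+2)\to\fa(k)$ for $k\geq1$ which commute with the actions of $\Sp$ and $\fh^+_{g,1}$.
\end{lem}

\begin{proof}
Only case (C) needs an argument. By the defining relations of $F$, the kernel of the surjection $F(\cL_{g,1})\to F(\cL_g)$ is spanned by the elements $\omega_0\cdot y$. In $\eta(\omega_0\cdot y)$, the leaves belonging to $y$ contribute an element of $H\otimes(\omega_0)$, which induces the zero derivation of $\cL_g$. The two remaining leaves contribute $\sum_i(x_i\otimes[y_i,y]-y_i\otimes[x_i,y])$, which is $\pm\ad y$. Hence $\eta(\omega_0\cdot y)$ maps to $0$ in $\fa$.
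\end{proof}

\begin{lem}\label{lem:ideal}
Let $\ell\geq2$, and put $I=P^{\geq\ell}$ and $Q=P/I$. Let $R$ be a graded $\Sp$-stable complement to $[I,I]$ in $I$. Then $I$ is the free Lie algebra on $R$, and
\begin{equation}\label{eq:R}
1-\ch R=p\,\ch UQ .
\end{equation}
In particular, $R$ has polynomial growth and $h_R(\rho)=1$. Moreover $R(j)=P(j)$ for $\ell\leq j<2\ell$.
\end{lem}

\begin{proof}
Since $UP$ is free over $UI$, the resolution \eqref{eq:res} shows that $H_*(I)$ is the homology of the complex
$$
UQ\otimes\Q\omega_0\to UQ\otimes H\to UQ,
$$
where again the first term is absent in case (B). In case (C) the first map is injective, because $UQ$ is a domain and $x_1\neq0$ in $Q$. Thus $H_2(I)=0$, so that the positively graded Lie algebra $I$ is free on $R\cong H_1(I)$. Taking Euler characteristics gives \eqref{eq:R}. The remaining statements hold because $Q$ is finite dimensional and $[I,I]\subset P^{\geq2\ell}$.
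\end{proof}

We note two consequences, which remain true over $\C$. First, non-zero homogeneous elements of $P^{\geq2}$ of different degrees do not commute, since commuting elements of a free Lie algebra are proportional. Second, for $a\geq2$ the bracket map
\begin{equation}\label{eq:wedge}
\wedge^2\bigl(P(a)\oplus\cdots\oplus P(2a-1)\bigr)\longrightarrow P
\end{equation}
is injective.

\begin{lem}\label{lem:marker}
Let $W\subset\Der P$ be a finite dimensional graded space of derivations of positive degree with $W\cap\ad P=0$. Then there exist an integer $\ell\geq2$, larger than all degrees occurring in $W$, and an element $e\in P(\ell)$ such that the map
$$
W\oplus\ad P^{<\ell}\longrightarrow P,\qquad D\longmapsto De,
$$
is injective.
\end{lem}

\begin{proof}
Let $J\geq1$ be a bound for the degrees in $W$, and put $X_0=W\oplus\ad P^{\leq J}$. By \eqref{eq:witt} we can choose $a>J+1$ such that $\dim P(a)$ and $\dim P(a+1)$ both exceed $\dim X_0$. We set $\ell=2a+1$ and extend scalars to $\C$.

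We claim that any non-zero derivation $D$ of degree $j$ with $1\leq j\leq J$ has rank at least $\dim X_0$ on $P(\ell)$. Choose $x\in H$ with $Dx\neq0$ and choose $0\neq y\in P(a)$. Since $2\leq\deg Dx<a$, we have
$$
D[x,y]-[x,Dy]=[Dx,y]\neq0 .
$$
Hence $D$ does not vanish on both $P(a)$ and $P(a+1)$. For $z\in P(a)$ and $z'\in P(a+1)$, the element $D[z,z']$ is the image of
$$
Dz\wedge z'+z\wedge Dz'
$$
under the injection \eqref{eq:wedge}. The two terms cannot cancel, because only the second one has a factor of degree $a$. If $Dz'\neq0$ for some $z'$, then $z\mapsto D[z,z']$ is injective on $P(a)$. If $Dz\neq0$ for some $z$, then the kernel of $z'\mapsto D[z,z']$ on $P(a+1)$ is contained in $\C\,Dz$. The claim follows in either case.

For each $j\leq J$, the variety of pairs $([D],e)\in\mathbb P(X_0(j))\times P(\ell)$ with $De=0$ therefore has dimension at most
$$
(\dim X_0-1)+(\dim P(\ell)-\dim X_0)<\dim P(\ell).
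$$
So there is a non-zero rational vector $e\in P(\ell)$ which is not killed by any non-zero homogeneous element of $X_0$. The remaining homogeneous elements of $W\oplus\ad P^{<\ell}$ are the derivations $\ad y$ with $J<\deg y<\ell$, and for these $[y,e]\neq0$ whenever $y\neq0$.
\end{proof}

\begin{proof}[Proof of Proposition $\ref{prop:upper}$]
Lift $W$ to a graded $\Sp$-submodule of $\fh^+_{g,1}$, and denote the image of this lift in $\Der P$ again by $W$. Then $W\cap\ad P=0$. Take $\ell$ and $e$ as in Lemma \ref{lem:marker}, and take $I$, $Q$ and $R$ as in Lemma \ref{lem:ideal}. Put
$$
X=W\oplus\ad P^{<\ell}.
$$
As a graded $\Sp$-module, $X$ is isomorphic to $W\oplus Q$. Its elements preserve $I$, and so they act on $F(I)$.

{\it Step $1$: passage from $\fa$ to $F(I)$.}
By Lemma \ref{lem:tree}, for large $k$ the module $(\fa/[W,\fa])(k)$ is a quotient of the degree $k+2$ part of $F(P)/WF(P)$. Since $\ad P$ acts trivially on $F(P)$, the inclusion $I\subset P$ induces a map
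$$
F(I)/XF(I)\longrightarrow F(P)/WF(P).
$$
If $x\in P$ and $y,z\in I$, then $x\cdot[y,z]=[x,y]\cdot z$ lies in the image of $F(I)$. Hence the cokernel of this map is a quotient of $P^{<\ell}\otimes(P^{<\ell}\oplus R)$, which has polynomial growth. We obtain
\begin{equation}\label{eq:step1}
m_V\bigl((\fa/[W,\fa])(k)\bigr)\leq m_V\bigl((F(I)/XF(I))(k+2)\bigr)+o(\gamma_k).
\end{equation}

{\it Step $2$: degeneration to an abelian action.}
Write $R=R_0\oplus R_1$ with $R_0=R(\ell)=P(\ell)$ and $R_1=R^{>\ell}$. The degrees of the elements of $X$ lie between $1$ and $\ell-1$, so that $D(R_0)\subset R_1$ for all $D\in X$. Let $\overline D$ be the derivation of $I=\Lie(R)$ which agrees with $D$ on $R_0$ and kills $R_1$. By Lemma \ref{lem:marker}, the map $D\mapsto\overline D$ is an isomorphism of graded $\Sp$-modules from $X$ onto a subspace $Y\subset\Hom(R_0,R_1)$, and the pair $(Y,e)$ satisfies the hypothesis of Proposition \ref{prop:tensor}.

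Define an $\Sp$-invariant auxiliary grading on $I$ and on $F(I)$ by giving level $2$ to $R_0$ and level $1$ to $R_1$. Then $\overline D$ lowers the level by exactly $1$. The derivation $D-\overline D$ kills $R_0$ and maps $R_1$ into $I$, where all levels are at least $1$. So it does not lower the level. It follows that the space of lowest level terms of the elements of $XF(I)$ contains $YF(I)$. Therefore
\begin{equation}\label{eq:step2}
m_V\bigl((F(I)/XF(I))(k+2)\bigr)\leq m_V\bigl(H_0(Y;F(I))_{k+2}\bigr).
\end{equation}

{\it Step $3$: the Euler characteristic.}
By \eqref{eq:tree}, the span of the trees with $m$ leaves in $F(\Lie(R))$ is a subfunctor of $R^{\otimes m}$. By Schur--Weyl duality it is the image of an idempotent in the group algebra of the symmetric group. Thus $F(I)$ is a direct summand of the $Y$-module $T(R)$, and Proposition \ref{prop:tensor} gives
\begin{equation}\label{eq:step3}
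\sum_{q\geq1}m_V\bigl(H_q(Y;F(I))_{k+2}\bigr)=O(\sigma^{-k})=o(\gamma_k).
\end{equation}

For a graded $\Sp$-module $A$, write $\Lambda(A)=\sum_q(-1)^q\ch\wedge^qA$. The equivariant Euler characteristic of the Koszul complex $\wedge Y\otimes F(I)$ is $\Lambda(W)\Lambda(Q)\ch F(I)$. The series $\Lambda(Q)=1/\ch UQ$ is a polynomial, and \eqref{eq:R} reads $\Lambda(Q)(1-\ch R)=p$. From \eqref{eq:tree} we have $\ch F(I)=\ch R-(1-\ch R)\ch I$. Hence, by \eqref{eq:cha},
$$
\Lambda(Q)\ch F(I)=\Lambda(Q)-p-p\,\ch I\equiv-p\,\ch P\equiv t^2\ch\fa
$$
modulo polynomials. Combining this with \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3}, we obtain
$$
m_V\bigl((\fa/[W,\fa])(k)\bigr)\leq\sum_{q,j}(-1)^q\,m_{V\otimes(\wedge^qW)(j)}\bigl(\fa(k-j)\bigr)+o(\gamma_k).
$$
The sum is finite, and $\gamma_{k-j}/\gamma_k\to\rho^j$. By Lemma \ref{lem:growth}, the right hand side divided by $\gamma_k$ tends to
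$$
c\dim V\sum_{q,j}(-1)^q\dim(\wedge^qW)(j)\,\rho^j=c\dim V\,\delta(W).
$$
This completes the proof.
\end{proof}

\section{Asymptotic freeness and the homology groups}\label{sec:free}

In this section, we show that the bound of Proposition \ref{prop:upper} is attained in the limit. We then prove Theorems \ref{thm:main}, \ref{thm:closed} and \ref{thm:inv}.

When we work in degree $k$, we denote by $M$ the ideal $\fa^{>k/2}$. Note that it depends on $k$.

\begin{prop}\label{prop:free}
Let $\fn\subset\fa$ be a graded Lie subalgebra which is also an $\Sp$-submodule. Then, as $k\to\infty$,
$$
m_V\bigl(H_0(\fn;M)_k\bigr)\sim\delta(\fn)\,c\dim V\,\gamma_k,\qquad
\sum_{q\geq1}m_V\bigl(H_q(\fn;M)_k\bigr)=o(\gamma_k).
$$
\end{prop}

\begin{proof}
Put $U=U\fn$ and $\delta=\delta(\fn)$. Let $B\cong H_0(\fn;M)$ be a graded $\Sp$-stable complement to $[\fn,M]$ in $M$. Then $B$ generates $M$, and we have an exact sequence of graded $\fn$-modules and $\Sp$-modules
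\begin{equation}\label{eq:pres}
0\to Z\to U\otimes B\to M\to0 .
\end{equation}
The modules $B$ and $Z$ depend on $k$ as well.

We have two estimates for $B$. If $j\geq k/2$, then $B(k-j)=0$. If $0\leq j<k/2$, then $\gamma_{k-j}\leq2^b\rho^j\gamma_k$. So Lemma \ref{lem:growth} gives
\begin{equation}\label{eq:dom}
m_{V'}(B(k-j))\leq2^bC\dim V'\,\rho^j\gamma_k
\end{equation}
for all $V'$, all $k$ and all $j\geq0$. Next fix $j$ and $J$, and put $W=\fn^{\leq J}$. For $k>2(j+J)$, the module $B(k-j)$ is a quotient of $(\fa/[W,\fa])(k-j)$. We apply Proposition \ref{prop:upper} and then let $J\to\infty$. This gives
\begin{equation}\label{eq:sup}
\limsup_{k\to\infty}\frac{m_{V'}(B(k-j))}{\gamma_k}\leq\delta\,c\dim V'\,\rho^j
\end{equation}
for any $V'$ on which $-1$ acts by $(-1)^{k-j}$.

Now fix $i\geq0$ and a module $V'$ on which $-1$ acts by $(-1)^{k-i}$. For $k>2i$, the sequence \eqref{eq:pres} yields
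\begin{equation}\label{eq:count}
m_{V'}(\fa(k-i))+m_{V'}(Z(k-i))=\sum_{j\geq0}m_{V'\otimes U(j)}\bigl(B(k-i-j)\bigr).
\end{equation}
Divide this equality by $\gamma_k$. The first term on the left tends to $c\dim V'\rho^i$. On the right, \eqref{eq:dom} bounds the terms by those of a fixed convergent series, namely a multiple of $h_U(\rho)$. Hence, by \eqref{eq:sup} and \eqref{eq:pbw}, the upper limit of the right hand side is at most
$$
\delta\,c\dim V'\rho^i\sum_{j\geq0}\dim U(j)\,\rho^j=c\dim V'\rho^i .
$$
The two values coincide. It follows that
\begin{equation}\label{eq:Z}
m_{V'}(Z(k-i))=o(\gamma_k).
\end{equation}
It also follows that the term $j=0$ converges to its bound in \eqref{eq:sup}, since the upper limit of the sum of the other terms is at most the sum of their bounds. For $i=0$ and $V'=V$, this is the first assertion.

Since $U\otimes B$ is a free module, $H_q(\fn;M)$ embeds in $H_{q-1}(\fn;Z)$ for $q\geq1$. Therefore
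$$
\sum_{q\geq1}m_V\bigl(H_q(\fn;M)_k\bigr)\leq\sum_{i\geq0}m_{V\otimes(\wedge\fn)(i)}\bigl(Z(k-i)\bigr).
$$
Each term on the right is $o(\gamma_k)$ by \eqref{eq:Z}. By \eqref{eq:pres} and \eqref{eq:dom}, the $i$-th term is at most
$$
2^bC\,\delta^{-1}\dim V\,\dim(\wedge\fn)(i)\,\rho^i\gamma_k .
$$
As $h_{\wedge\fn}(\rho)<\infty$, dominated convergence gives the second assertion.
\end{proof}

Next we pass to trivial coefficients.

\begin{prop}\label{prop:hom}
$\mathrm{(i)}$ As $k\to\infty$, we have
$$
m_V(H_1(\fa)_k)\sim\delta(\fa)\,m_V(\fa(k)),\qquad
\sum_{q\geq2}m_V(H_q(\fa)_k)=o\bigl(m_V(\fa(k))\bigr).
$$

$\mathrm{(ii)}$ As $k\to\infty$ through even integers, we have
$$
\dim H_1(\fa^{\Sp})_k\sim\delta(\fa^{\Sp})\dim\fa(k)^{\Sp},\qquad
\sum_{q\geq2}\dim H_q(\fa^{\Sp})_k=o\bigl(\dim\fa(k)^{\Sp}\bigr).
$$
\end{prop}

\begin{proof}
A monomial of degree $k$ in $\wedge\fa$ has at most one factor in $M$. So the exterior product gives an exact sequence of Chevalley--Eilenberg complexes
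$$
0\to C_{*-1}(\fa;M)_k\to C_*(\fa)_k\to\overline C_*\to0,
$$
where $\overline C_*$ is spanned by the monomials of degree $k$ all of whose factors have degree at most $k/2$.

We show that $\overline C_*$ is negligible. In a monomial of $\overline C_q$, the largest degree $j$ of a factor satisfies $k/q\leq j\leq k/2$. Hence $\overline C_q$ is a subquotient of
$$
\bigoplus_{k/q\leq j\leq k/2}\fa(j)\otimes(\wedge^{q-1}\fa)(k-j).
$$
For these $j$ we have $\gamma_j\leq q^b\rho^{k-j}\gamma_k$. By Lemma \ref{lem:growth},
$$
\sum_qm_V(\overline C_q)\leq C\dim V\,\gamma_k\sum_{i\geq k/2}\ \sum_{q\geq1}q^b\dim(\wedge^{q-1}\fa)(i)\,\rho^i .
$$
The double sum is a tail of a convergent series, because the sum over all $i\geq0$ is at most
$$
\sum_{q\geq1}q^b\,\frac{h_{\fa}(\rho)^{q-1}}{(q-1)!}<\infty
$$
by \eqref{eq:conv}. Thus $\sum_qm_V(\overline C_q)=o(\gamma_k)$. Now $\mathrm{(i)}$ follows from the long exact sequence and Proposition \ref{prop:free} for $\fn=\fa$.

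For $\mathrm{(ii)}$, take $G=\Sp$, $V=\Q$ and $\fn=\fa^{\Sp}$. In the same way, $C_*(\fn)_k$ contains the subcomplex
$$
C_{*-1}(\fn;M^{\Sp})_k=C_{*-1}(\fn;M)_k^{\Sp},
$$
and the quotient embeds in $\overline C_*^{\,\Sp}$. So Proposition \ref{prop:free} applies again.
\end{proof}

\begin{proof}[Proof of Theorems $\ref{thm:main}$, $\ref{thm:closed}$ and $\ref{thm:inv}$]
The positivity of the constants was shown in Section \ref{sec:growth}, and $\delta_{g,1}<1$ because $\fa\neq0$. The statement for $\fh_g^+$ is Proposition \ref{prop:hom} $\mathrm{(i)}$ in case (C). The other Lie algebras are extensions
\begin{align*}
&0\to\Q\zeta\to\fh^+_{g,1}\to\fa\to0, &&0\to\Q\zeta\to\fh^{\Sp}_{g,1}\to\fa^{\Sp}\to0 &&\text{in case (B)},\\
&0\to\cL_g\to\fh^+_{g,*}\to\fa\to0 && &&\text{in case (C)}.
\end{align*}
Write any one of them as $0\to N\to\widetilde{\mathfrak g}\to\mathfrak g\to0$. The homology of $N$ is finite dimensional, and each $H_q(N)$ is concentrated in a single degree. Hence $\mathfrak g$ acts trivially on it, and the Hochschild--Serre spectral sequence has
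$$
E^2_{i,q}=H_i(\mathfrak g)\otimes H_q(N).
$$
In a large degree $k$ the column $i=0$ vanishes, and the columns $i\geq2$ are negligible in total by Proposition \ref{prop:hom}. No non-zero differential leaves the column $i=1$, and those which enter it come from the columns $i\geq3$. Therefore $H_{q+1}(\widetilde{\mathfrak g})_k$ agrees with $(H_1(\mathfrak g)\otimes H_q(N))_k$ up to errors whose sum over $q$ is negligible. By Proposition \ref{prop:hom} and Lemma \ref{lem:growth}, the limiting ratio is $\delta(\mathfrak g)\,h_{H_q(N)}(\rho)$.

For $N=\Q\zeta$, the non-zero values of $h_{H_q(N)}(\rho)$ are $1$ and $\rho^2=1/4g^2$. For $N=\cL_g$, they are $1$, $2g\rho$ and $\rho^2$ by \eqref{eq:res}. This gives all the stated limits.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:main}$]
Combine Theorem \ref{thm:main} $\mathrm{(i)}$ with Lemma \ref{lem:growth} for $G=\Sp$, where $b=2+g(2g+1)/2$.
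\end{proof}

\section{Subalgebras of small growth and the Johnson cokernel}\label{sec:johnson}

In this section, we prove Theorem \ref{thm:johnson}. We call a graded vector space {\it thin} if its Hilbert series converges at some point larger than $\rho$. The proof of the next statement follows the idea of Anick \cite{anick}.

\begin{prop}\label{prop:thin}
Let $\fn\subset\fa$ be the Lie subalgebra generated by a thin graded subspace $A$. Then $U\fn$ is thin, and hence so are $\fn$ and $\wedge\fn$.
\end{prop}

\begin{proof}
Put $U=U\fn$. For an integer $L\geq1$, set
$$
S_L(t)=\sum_{i\leq L<i+j}\dim U(i)\dim A(j)\,t^{i+j}.
$$
Consider a product of homogeneous elements of $A$ whose degree exceeds $L$. We cut it just before and just after the first factor at which the degree of the partial product exceeds $L$. This shows that
$$
h_U\leq h_{U^{\leq L}}+S_L\,h_U
$$
coefficientwise. The number $S_L(\rho)$ is bounded by a tail of the convergent series $h_U(\rho)h_A(\rho)$, so that $S_L(\rho)<1$ for some $L$. Since $A$ is thin and $i$ is bounded, $S_L$ converges beyond $\rho$. Choose $\sigma>\rho$ with $S_L(\sigma)<1$. Then every partial sum of $h_U(\sigma)$ is at most $h_{U^{\leq L}}(\sigma)/(1-S_L(\sigma))$.
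\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:johnson}$]
We are in case (C). Put $\fn=\Img\tau_g$. Hain \cite{hain} proved that $\fn$ is generated by its degree $1$ part for $g\geq3$. By Proposition \ref{prop:thin}, the Hilbert series of $\fn$ and $\wedge\fn$ converge at some $\sigma>\rho$. Together with Lemma \ref{lem:growth}, this proves $\mathrm{(i)}$.

For $\mathrm{(ii)}$, consider the maps of complexes
$$
C_*(\fn;M)_k\longrightarrow C_*(\fn;\fa)_k\longrightarrow C_*(\fn;\fa/\fn)_k .
$$
The first map is injective with cokernel $\bigoplus_{j\geq k/2}(\wedge\fn)(j)\otimes\fa(k-j)$, which has dimension $O(\rho^{-k}(\rho/\sigma)^{k/2})$. The second is surjective with kernel $(\wedge\fn\otimes\fn)(k)$, which has dimension $O(\sigma^{-k})$. Both dimensions are $o(\gamma_k)$, and the claim follows from Proposition \ref{prop:free}.
\end{proof}

\begin{remark}
Proposition \ref{prop:thin} still applies if we add to the degree $1$ part the trace components $S^{2k+1}H$ and one Galois element in each degree $4k+2$. The Lie subalgebra generated by all of these is therefore an exponentially small part of $\fh^+_{g,1}$, and likewise of $\fh_g^+$.
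\end{remark}

\section{Values of the constant $\delta_{g,1}$}\label{sec:const}

In this section, we rewrite the slowly convergent product for $\delta_{g,1}$ as a rapidly convergent series. We are in case (B), and we put $n=2g$.

\begin{prop}\label{prop:const}
We have
$$
-\log\delta_{g,1}=\binom n2-\frac1{n^2}+\sum_{r\geq2}\frac{h_{\fa}(n^{-r})}{r}.
$$
In particular, $\log\delta_{g,1}=-2g^2+O(g)$ as $g\to\infty$.
\end{prop}

\begin{proof}
Expanding the logarithm gives $-\log\delta_{g,1}=\sum_{r\geq1}h_{\fa}(n^{-r})/r$. From $\dim\fh_{g,1}(k)=n\dim P(k+1)-\dim P(k+2)$ we obtain
$$
t^2\bigl(h_{\fa}(t)+t^2\bigr)=(nt-1)h_P(t)+nt-\binom{n+1}2t^2 .
$$
By \eqref{eq:witt}, the series $h_P(t)$ grows only logarithmically as $t$ increases to $1/n$. Hence $h_{\fa}(1/n)=\binom n2-n^{-2}$. Finally, the bound $\dim\fa(k)\leq n^{k+2}$ shows that the sum over $r\geq2$ is $O(n)$.
\end{proof}

Table \ref{tab:dim} lists the first terms of $h_{\fa}$ for $g=1$ and $g=2$, together with the values given by Proposition \ref{prop:const}.

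\begin{table}[h]
\caption{Dimensions of $\fa(k)$ and values of $\delta_{g,1}$}
\begin{center}
\begin{tabular}{|c|r|r|r|r|r|r|r|r|c|c|}
\hline
$k$ & $1$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$ & $-\log\delta_{g,1}$ & $\delta_{g,1}$\\
\hline
$g=1$ & $0$ & $0$ & $0$ & $3$ & $0$ & $6$ & $4$ & $13$ & $\approx0.757$ & $\approx0.469$\\
\hline
$g=2$ & $4$ & $19$ & $36$ & $146$ & $340$ & $1200$ & $3520$ & $11726$ & $\approx6.133$ & $\approx0.00217$\\
\hline
\end{tabular}
\end{center}
\label{tab:dim}
\end{table}

\begin{thebibliography}{99}

\bibitem{anick}
D.~Anick, {\it The smallest singularity of a Hilbert series}, Math. Scand. 51 (1982), 35--44.

\bibitem{ak}
M.~Asada and M.~Kaneko, {\it On the automorphism group of some pro-$l$ fundamental groups}, Adv. Stud. Pure Math. 12 (1987), 137--159.

\bibitem{bartholdi}
L.~Bartholdi, {\it The rational homology of the outer automorphism group of $F_7$}, New York J. Math. 22 (2016), 191--197.

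\bibitem{bk}
R.~M.~Bryant and L.~G.~Kov\'acs, {\it Lie representations and groups of prime power order}, J. London Math. Soc. (2) 17 (1978), 415--421.

\bibitem{cnw}
J.~Chover, P.~Ney and S.~Wainger, {\it Functions of probability measures}, J. Analyse Math. 26 (1973), 255--302.

\bibitem{conant}
J.~Conant, {\it The Lie Lie algebra}, Quantum Topol. 8 (2017), 667--714.

\bibitem{ckv}
J.~Conant, M.~Kassabov and K.~Vogtmann, {\it Hairy graphs and the unstable homology of $\mathrm{Mod}(g,s)$, $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$}, J. Topol. 6 (2013), 119--153.

\bibitem{cv}
J.~Conant and K.~Vogtmann, {\it On a theorem of Kontsevich}, Algebr. Geom. Topol. 3 (2003), 1167--1224.

\bibitem{gvw}
M.~Grego, T.~V\'itek and T.~Willwacher, {\it The homology of $\mathrm{Out}(F_8)$ and $\mathrm{Aut}(F_7)$}, arXiv:2609.30872.

\bibitem{hain}
R.~Hain, {\it Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. 10 (1997), 597--651.

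\bibitem{kontsevich}
M.~Kontsevich, {\it Formal (non)commutative symplectic geometry}, in: The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993, 173--187.

\bibitem{kostant}
B.~Kostant, {\it Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem{krw}
A.~Kupers and O.~Randal-Williams, {\it On the Torelli Lie algebra}, Forum Math. Pi 11 (2023), e13.

\bibitem{labute}
J.~Labute, {\it On the descending central series of groups with a single defining relation}, J. Algebra 14 (1970), 16--23.

\bibitem{levine}
J.~Levine, {\it Addendum and correction to: Homology cylinders: an enlargement of the mapping class group}, Algebr. Geom. Topol. 2 (2002), 1197--1204.

\bibitem{ms}
G.~Massuyeau and T.~Sakasai, {\it Morita's trace maps on the group of homology cobordisms}, J. Topol. Anal. 12 (2020), 775--818.

\bibitem{morita93}
S.~Morita, {\it Abelian quotients of subgroups of the mapping class group of surfaces}, Duke Math. J. 70 (1993), 699--726.

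\bibitem{morita06}
S.~Morita, {\it Cohomological structure of the mapping class group and beyond}, Proc. Sympos. Pure Math. 74 (2006), 329--354.

\bibitem{mss15}
S.~Morita, T.~Sakasai and M.~Suzuki, {\it Structure of symplectic invariant Lie subalgebras of symplectic derivation Lie algebras}, Adv. Math. 282 (2015), 291--334.

\bibitem{mss18}
S.~Morita, T.~Sakasai and M.~Suzuki, {\it An abelian quotient of the symplectic derivation Lie algebra of the free Lie algebra}, Exp. Math. 27 (2018), 302--315.

\bibitem{nw}
F.~Naef and T.~Willwacher, {\it The Johnson homomorphism, embedding calculus and graph complexes}, arXiv:2602.09915.

\end{thebibliography}

\end{document}
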